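\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ct}{\tilde{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\title{Family Floer theory and non-abelianization\\ for non-exact spectral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the family Floer cohomology local system of a smooth complete spectral curve is its Gaiotto--Moore--Neitzke non-abelianization. The curve may have any rank and any ramification, it need not be exact, and no adiabatic limit is taken. The identity holds coefficient by coefficient at all but countably many phases, and on each side of every remaining phase. We also bound the coefficients exponentially, so that the Novikov series converge and define complex local systems.
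\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Statement of results}

Let $C$ be a closed Riemann surface and let $\Ct$ be the complement of a finite, possibly empty, set of punctures. Let $\pi:X\to\Ct$ be the holomorphic cotangent bundle, with fibres $F_z$, Liouville form $\lambda=p\,dz$ and symplectic form $\Omega=d\lambda$. Meromorphic $k$-differentials $\phi_k$ on $C$, holomorphic on $\Ct$, define a \emph{spectral curve}
\[
\Sigma=\{\lambda^N+\phi_1\lambda^{N-1}+\dots+\phi_N=0\}\subset X .
\]
We assume throughout that $\Sigma$ is smooth and \emph{complete}. The second condition means that near each puncture $z=0$ the sheets satisfy $|\lambda_i-\lambda_j|\geq c\,|dz/z|$ for $i\neq j$ and some $c>0$. For $\lambda^2=\phi$, punctured at the poles, the two conditions say that $\phi$ has simple zeroes and no simple poles.

For every phase $\theta$, the curve and the fibres are Lagrangian for $\omega_\theta=\Re(e^{-i\theta}\Omega)$. Put $Z(a)=\int_a\lambda$ for a path $a$ in $\Sigma$. We call $\theta$ \emph{resonant} if $e^{-i\theta}Z(\gamma)\in\mathbb R\setminus\{0\}$ for some loop $\gamma$ in $\Sigma$ that is contractible in $X$. Only countably many phases are resonant.

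Take a path $\wp$ in $\Ct$ and a homotopy class $a$ of paths in $\Sigma$ between points over the ends of $\wp$. The path-lifting rule of Gaiotto, Moore and Neitzke \cite{GMN} attaches to them a coefficient $\bF_\theta(\wp,a)$, computed from the spectral network. These coefficients define non-abelianization. Floer theory attaches to them the signed number $n_\theta(\wp,a)$ of continuation strips with one side on $\Sigma$, in the class $a$, and the other on the moving fibre $F_{\wp(s)}$. These numbers define the family Floer local system $z\mapsto HF(\Sigma,F_z)$ over the Novikov field $\Lambda$. They are computed with a family $J_\theta$ of \emph{admissible} almost complex structures (Definition~\ref{def:adm}), which always exists.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a smooth complete spectral curve, and let $J_\theta$ be admissible.
\begin{enumerate}
\item[(i)] If $\theta$ is non-resonant, then
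\[ n_\theta(\wp,a)=\bF_\theta(\wp,a) \]
for every path $\wp$ with generic endpoints and every $a$. Hence the family Floer local system of an almost flat $GL(1;\mathbb C)$-local system $\cL$ on $\Sigma$ is the non-abelianization of $\cL$.
\item[(ii)] Let $\theta$ be arbitrary, and suppose that the ends of $\wp$ are not branch values. The one-sided limits $n_{\theta\pm}(\wp,a)=\bF_{\theta\pm}(\wp,a)$ exist and define local systems on $\Ct$. Suppose also that there is no non-constant $J_\theta$-holomorphic disc on $\Sigma$, and no such strip between $\Sigma$ and the fibre at either end of $\wp$. Then $n_\theta(\wp,a)$ is defined and equals both limits.
\end{enumerate}
\end{theorem}

The existence of $\bF_\theta$ is part of the assertion. Section~\ref{sec:nonab} formulates a spectral network, together with its multiplicities, as a \emph{soliton count}. The formulation needs no general position assumption on the walls.

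\begin{theorem}\label{thm:network}
At every non-resonant phase, $\Sigma$ has exactly one soliton count for each almost flat sign system.
\end{theorem}

For a non-exact curve the series $\sum_a n_\theta(\wp,a)[a]$ can be infinite, and the walls can be dense. The series converge nevertheless. Fix a metric on $\Sigma$ with cylindrical ends, and let $\ell(a)$ be the infimum of the lengths of paths in the class $a$.

\begin{theorem}\label{thm:conv}
For every $\kappa\geq0$ there is $R>0$ such that, for each $\wp$ as in Theorem~\ref{thm:main}(ii),
\begin{equation}\label{eq:bound}
\sup_{\theta,\pm}\ \sum_a|n_{\theta\pm}(\wp,a)|\exp\big(\kappa\,\ell(a)-R\Re(e^{-i\theta}Z(a))\big)<\infty .
\end{equation}
Consequently, for every almost flat $\cL$ there is $R_\cL$ such that the Floer parallel transports, weighted by $e^{-Z(a)/\hbar}$, converge absolutely when $\Re(e^{i\theta}/\hbar)\geq R_\cL$. The convergence is locally uniform in $\cL$, and the sums define $GL(N;\mathbb C)$-local systems on $\Ct$.
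\end{theorem}

Nho \cite[Theorem 1.1]{Nho} identified Floer theory with non-abelianization for the curve $\epsilon\Sigma$, when $N=2$, the form $\Re\lambda$ is exact on $\Sigma$, and $\epsilon$ is small. We recover this for every $\epsilon>0$ in Corollary~\ref{cor:exact}. Casals and Nho \cite[Theorem 3]{CN} treated exact Lagrangians of any rank in the limit $\epsilon\to0$, and asked whether exactness can be removed. Theorem~\ref{thm:main} answers their question for smooth complete spectral curves. Their exact Lagrangians need not be holomorphic, and that part of their theorem is not covered here. Quantized versions of non-abelianization are obtained by curve counting in \cite{ELPS,HTY}.

Spectral networks of higher rank, with simple branching, were constructed for a dense set of phases by Kuwagaki \cite{Ku} and in \cite[Theorem 1]{CN}. Theorem~\ref{thm:network} allows all non-resonant phases and arbitrary ramification. The paper \cite{Ku} also announces a forthcoming interpretation of its trees as holomorphic discs, which we have not seen. Kontsevich and Soibelman \cite[\S6.1]{KS} discuss the Floer theory of $\Sigma$ and a fibre, with exponential estimates as an assumption. Fenyes \cite{Fen} studied convergence for dense networks of rank two, in the direction of abelianization.

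Our argument uses several known ideas. A holomorphic curve in a hyperk\"ahler manifold has a central charge of prescribed phase; Solomon and Verbitsky \cite{SV} used this to exclude discs. Lin \cite{Lin} combined the same constraint with wall-crossing and decreasing area to tropicalize discs on K3 surfaces, and we follow that strategy for cotangent fibres. Induction on mass goes back to \cite{GMN}. The dimension count in Lemma~\ref{lem:rays} is modelled on the index of rigidity \cite{Katz}.

We compute signed counts only. Thus we do not generalize the non-existence theorem for individual strips in \cite[Theorem 1.2]{Nho}. Nor do we express the jump at a resonant phase in terms of disc counts.

\subsection{Set-up}
Section~\ref{sec:curves} defines soliton counts and non-abelianization. Section~\ref{sec:floer} constructs the Floer counts and restricts the classes that occur along short paths. Section~\ref{sec:local} proves that soliton counts are unique, and Section~\ref{sec:conv} bounds them. Section~\ref{sec:wall} extracts a soliton count from Floer theory and proves the three theorems.

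\subsection{Conventions}
\begin{itemize}
\item When $\theta$ is fixed, we absorb $e^{-i\theta}$ into $\lambda$, $\Omega$ and $Z$, and drop $\theta$ from the notation. Thus $\omega=\Re\Omega$.
\item A \emph{class} is a homotopy class of paths in $\Sigma$ with fixed ends. Paths and operators are composed from left to right.
\item Hamiltonian vector fields satisfy $i_{X_H}\omega=-dH$. We write $X_K=\pi^{-1}(K)$.
\item $C^\circ$ is the complement of the branch values in $\Ct$, and $\Sigma^\circ$ is the part of $\Sigma$ above it.
\item A \emph{disc about $z$} is a closed coordinate disc centred at $z$ that contains no branch value other than possibly $z$.
\end{itemize}

\section{Spectral curves and non-abelianization}\label{sec:curves}
In this section $\theta$ is fixed and non-resonant.

\subsection{Charges and walls}
A \emph{charge at $z$} is a class with both ends over $z$ whose projection is a contractible loop. Sliding the ends topologizes the set of all charges. Over $C^\circ$ it is a covering space, on which $Z$ is holomorphic. Near a charge from sheet $i$ to sheet $j$ we have $dZ=\lambda_j-\lambda_i$. We write $Z>0$ to mean that $Z$ is real and positive.

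\begin{lemma}\label{lem:acyclic}
If $a_1,\dots,a_m$ are composable charges at $z$ with $Z(a_i)>0$, then their $m+1$ endpoints are distinct. In particular $m\leq N-1$.
\end{lemma}
\begin{proof}
Otherwise some product $a_i\cdots a_j$ is a loop with $Z>0$ that is contractible in $X$.
\end{proof}

Let $\Gamma$ be the set of charges over $C^\circ$ with $Z>0$. By the lemma $dZ\neq0$ along $\Gamma$. So $\Gamma$ is a countable union of analytic arcs, which we orient by increasing $Z$. They project to WKB trajectories, the potential walls. A point of $C^\circ$ is \emph{generic} if it is not in the image of $\Gamma$. A \emph{crossing point} is a point where the images of two arcs meet without coinciding as germs. Generic points are dense, and crossing points are countable.

Let $U$ be a disc about $z$. The part of $\Sigma$ above $U$ is a disjoint union of discs, one for each point of $\Sigma$ over $z$. Consider a class with ends above $U$ whose projection is homotopic to a path in $U$. Joining its ends to the centres of these discs gives a charge at $z$, and we say that the class lies in the \emph{block} of that charge. Blocks compose as their central charges do. The blocks of constant paths are \emph{trivial}.

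Let $a$ be a charge at $z$ that is constant or has $Z(a)>0$. After a substitution $z=t^q$, the function $Z$ is holomorphic on the charges in its block. So for small $U$, the part of $\Gamma$ in this block above $U\setminus\{z\}$ consists of finitely many arcs ending at $a$. We call them \emph{half-edges}. The half-edges at a constant charge are called \emph{rays}; they occur only at ramification points.

If $Z(a)>0$, then $a$ joins two distinct points $x,y$, and $dZ=(p_y-p_x+o(1))\,dz$ on its block. Therefore there is one outgoing half-edge for each pair consisting of a sheet through $x$ and a sheet through $y$. All of them leave $z$ in the same direction $v$. The incoming half-edges lie in the direction $-v$.

\subsection{Non-abelianization}\label{sec:nonab}
A \emph{sign system} is a local system $\sigma$ of infinite cyclic groups on $\Sigma^\circ$. A rank one local system on $\Sigma^\circ$ is \emph{almost flat} if its holonomy is $(-1)^{k-1}$ around each point of $\Sigma\setminus\Sigma^\circ$ of ramification index $k\geq1$. For simple branching this is the notion of \cite{HN}.

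For $z,z'\in C^\circ$, let $\mathcal A(z,z')$ consist of the formal sums $\sum c_a[a]$ over classes $a$ from a point $x$ over $z$ to a point $y$ over $z'$. The coefficients are $c_a\in\Hom(\sigma_x,\sigma_y)\otimes\mathbb Q$, and for each $E$ only finitely many non-zero terms may have $\Re Z(a)\leq E$. Sums are multiplied by concatenation, and non-composable classes have product zero. For a path $\wp$ in $C^\circ$, let $D(\wp)$ be the sum of its $N$ lifts, with the parallel transports of $\sigma$ as coefficients.

Let $\mu$ assign an element $\mu(a)\in\Hom(\sigma_{a(0)},\sigma_{a(1)})\otimes\mathbb Q$ to each $a\in\Gamma$ outside a discrete set. We impose the following local finiteness condition.
\begin{itemize}
\item[(S1)] For each $z\in\Ct$ and $E>0$ there is a disc $U$ about $z$ such that, above $U\setminus\{z\}$, the set where $\mu\neq0$ and $Z\leq E$ lies in finitely many half-edges. Each of them belongs to a charge at $z$ that is constant or has $Z>0$, and $\mu$ is constant on each.
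\end{itemize}
In particular, a wall can have zero mass only at a ramification point.

A piecewise analytic path in $C^\circ$ with generic ends is \emph{transverse} if it crosses the images of the arcs of $\Gamma$ transversally, and avoids the crossing points and the points over which $\mu$ is undefined. These are countably many conditions, so generic broken lines are transverse. At a point where such a path $\wp$ meets the image of $\Gamma$, define the \emph{wall factor}
\[
S=\exp\Big(\sum\pm\mu(a)[a]\Big).
\]
The sum is over the $a\in\Gamma$ above that point, and the sign is $+$ if $\wp$ crosses the arc through $a$ from right to left. The exponential is a polynomial by Lemma~\ref{lem:acyclic}. Unless composable walls overlap, it equals $1+\sum\pm\mu(a)[a]$, which is the detour rule of \cite{GMN}. Set
\begin{equation}\label{eq:detour}
\bF(\wp)=D(\wp_0)\,S_1\,D(\wp_1)\,S_2\cdots=\sum_a\bF(\wp,a)[a],
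\end{equation}
where the crossings cut $\wp$ into the pieces $\wp_i$. More precisely, keep only the charges with $Z\leq E$, so that the product is finite, and let $E\to\infty$. A term that uses a charge with $Z>E$ has $\Re Z>E-c(\wp)$, so the limit exists.

\begin{definition}
The function $\mu$ is a \emph{soliton count} if it satisfies (S1) and
\begin{itemize}
\item[(S2)] $\bF(\wp)$ depends only on the homotopy class of $\wp$ in $\Ct$.
\end{itemize}
The image of its support is the \emph{spectral network}.
\end{definition}

Homotopy invariance is also how \cite{GMN} determines the multiplicities. We check in Section~\ref{sec:unique} that a soliton count obeys their recursive construction.

Suppose that $\sigma$ and $\cL$ are almost flat. Then $\bar\cL=\cL\otimes\sigma$ extends over $\Sigma$, and $\cL=\sigma\otimes\bar\cL$. Let $\Lambda$ be the field of series $\sum c_iT^{r_i}$ with $c_i\in\mathbb C$ and real $r_i\to\infty$. The \emph{non-abelianization} of $\cL$ has fibre $\bigoplus_{x\mapsto z}\cL_x\otimes\Lambda$ at a generic point $z$, and parallel transport
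\begin{equation}\label{eq:transport}
\sum_a\bF(\wp,a)\otimes\bar\cL(a)\,T^{\Re Z(a)}.
\end{equation}
Two almost flat sign systems differ by a sign system $\eta$ that extends over $\Sigma$. The rule $\mu(a)\mapsto\mu(a)\otimes\eta(a)$ matches their soliton counts and leaves \eqref{eq:transport} unchanged.

\subsection{Towards the proof of Theorem~\ref{thm:main}}
For an admissible $J$, the form $\Omega$ is real and positive on every $J$-holomorphic curve. So $\Sigma$ bounds no discs, and the boundary of a strip between $\Sigma$ and $F_z$ is a charge with $Z>0$. It follows that Floer parallel transport along a short path differs from $D$ only across the images of $\Gamma$. This produces a soliton count. We never construct a strip from a flow tree. Instead, we show that (S1) and (S2) have at most one solution.

\section{Floer theory on the cotangent bundle}\label{sec:floer}
We use the classical Fredholm theory, orientations and gluing for strips \cite[\S\S8--12]{Sei}, together with Gromov compactness. No virtual techniques are needed. We also use the monotonicity lemma \cite{Sik}. In bounded geometry, it gives a positive lower bound on the area of a non-constant holomorphic curve that is proper in a ball of fixed radius and passes through its centre. The curve may have boundary in the ball on a Lagrangian of bounded geometry.

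\subsection{Admissible almost complex structures}
Let $I$ be the complex structure of $X$. Let $J_0$ be compatible with $\omega_0$, and suppose that the metric $g=\omega_0(\cdot,J_0\cdot)$ is $I$-invariant. The identity $\Omega(Iv,w)=\Omega(v,Iw)$ shows that $J_0$ anticommutes with $I$. Hence $J_\theta=J_0e^{-\theta I}$ is an $\omega_\theta$-compatible almost complex structure with the same metric $g$. Since $\Im(e^{-i\theta}\Omega)(v,J_\theta v)=-g(Iv,v)=0$, we have
\begin{equation}\label{eq:phase}
e^{-i\theta}\,\Omega(v,J_\theta v)=|v|^2 .
\end{equation}

\begin{definition}\label{def:adm}
Such a family $J_\theta$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(J1)] Over each compact subset of $\Ct$, it is invariant under fibrewise dilation outside a compact subset of $X$.
\item[(J2)] For each compact $K\subset\Ct$ and $E>0$ there is a compact $K'\subset\Ct$ with the following property, for all $\theta$. Let $u$ be a smooth map from a closed disc to $X$ whose boundary meets $X_K$ and lies in $\Sigma\cup X_K$. If $u$ is $J_\theta$-holomorphic outside $u^{-1}(X_K)$, with area at most $E$ there, then $u$ lies in $X_{K'}$.
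\end{itemize}
\end{definition}

\begin{lemma}
Admissible families exist.
\end{lemma}
\begin{proof}
Choose a conformal metric $g_C$ on $\Ct$ that equals $|dw|^2$ near each puncture, where $w=\log z$. On the horizontal and vertical subspaces of $TX$, put
\[ g_{con}=\rho(|p|)\,g_C\oplus\rho(|p|)^{-1}g_C^{-1}. \]
Here $\rho\geq1$ is smooth, equals $1$ near $0$, and satisfies $\rho(r)=r$ for large $r$. This is the metric of the conical Sasaki structure in \cite[\S3.1]{Nho}. It is $I$-invariant because $g_C$ is K\"ahler. Its almost complex structures are dilation invariant at vertical infinity and translation invariant in the ends. They therefore have bounded geometry; see \cite[Lemma 2.43]{GPS}.

The curve $\Sigma$ need not have bounded geometry for $g_{con}$, so we modify the metric. In an end, write the sheets as $p=f_i(w)$, with $|f_i-f_j|\geq c$. For large integers $m$, consider the disjoint compact tubes
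\[ |\Re w+4m|\leq1,\qquad |p-f_i(w)|\leq c/3. \]
On a tube, $(w,p-f_i(w))$ are holomorphic Darboux coordinates in which $\Sigma$ is linear. Choose an $I$-invariant metric $g'$ that is Euclidean in these coordinates on the tubes. Let it equal $g_{con}$ outside compact neighbourhoods of the tubes, contained in $|\Re w+4m|<3/2$. Write $\omega_0=g'(A\cdot,\cdot)$ and put $J_0=A(-A^2)^{-1/2}$. Since $A$ anticommutes with $I$, the metric of $J_0$ is $I$-invariant. It agrees with $g'$ on the tubes and wherever $g'=g_{con}$. Condition (J1) is clear.

Let $u$ be as in (J2). Suppose that its boundary reaches a level $\Re w=-4m$ beyond $K$. Monotonicity in a Euclidean ball inside the tube gives a definite amount of area there. So the boundary crosses boundedly many such levels. Beyond them, each level $\Re w=-4m-2$ that $u$ reaches costs a definite amount of area, by interior monotonicity for $g_{con}$. This proves (J2).
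\end{proof}

\subsection{Continuation strips}
Let $\wp:\mathbb R\to\Ct$ be a smooth path that is constant for large $|s|$. Choose a vector field $\xi_s$ on $\Ct$, compactly supported in $\mathbb R\times\Ct$, with $\xi_s(\wp(s))=\wp'(s)$. The Hamiltonian $H_s=\Re\lambda(\xi_s)$ generates the cotangent lift $\psi_s$ of its flow. Let $G$ be a compactly supported function on $\mathbb R\times(0,1)\times X$, which serves as a perturbation. A \emph{continuation strip} is a finite energy map $u:\mathbb R\times[0,1]\to X$ with
\begin{equation}\label{eq:cont}
\partial_su-X_{H_s+G}(u)+J\partial_tu=0,\qquad u(s,0)\in\Sigma,\qquad u(s,1)\in F_{\wp(s)},
\end{equation}
that converges to intersection points as $s\to\pm\infty$. Its class is $a=[u(\cdot,0)]$, and $\pi(a)$ is homotopic to $\wp$. Stokes' theorem gives
\begin{equation}\label{eq:energy}
E(u):=\iint|\partial_tu|^2=\Re Z(a)-\int H_s(u(s,0))\,ds-\iint(\partial_tG)(s,t,u).
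\end{equation}
The last two terms are bounded in terms of the data, because $\Sigma$ is proper over $\Ct$.

\begin{lemma}\label{lem:confine}
Let $(\theta,\wp,\xi,G)$ range over a compact family with common supports. The continuation strips of energy at most $E$ lie in a compact subset of $X$.
\end{lemma}
\begin{proof}
Choose $K$ containing the paths and the projected supports in its interior. Applying (J2) to long rectangles confines the strips to some $X_{K'}$.

Put $v=\psi_s^{-1}u$. Its upper boundary lies on a fixed fibre $F$, and its lower boundary lies in a fixed compact set. Every unit interval contains an $s$ with $\int_0^1|\partial_tu|^2dt\leq E$. The corresponding segment of $v$ has bounded length, so it lies in a fixed compact set $Y$. These segments cut the strip into rectangles of width at most $2$, whose boundaries lie in $Y\cup F$.

Enlarge $Y$ to contain the support of the transformed perturbation. Outside $Y$, the graph of $v$ over such a rectangle is holomorphic for the product of the complex structure of the strip with $\psi_s^*J$. Its area there is at most $E+2$. The structures $\psi_s^*J$ and the fibre $F$ are dilation invariant at infinity, so the product has bounded geometry over $K'$ \cite[Lemmas 2.43, 2.44]{GPS}. Monotonicity now bounds the distance of $v$ from $Y$.
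\end{proof}

Choose spin structures on $\Sigma$ and $\Ct$. The second gives a continuous family of spin structures on the fibres. For $x\in\Sigma^\circ$, let $\sigma_x$ be the orientation line of $x$ as a transverse intersection point of $\Sigma$ with a fibre. These lines form a sign system $\sigma$. They vary continuously with $\theta\in\mathbb R$, and we identify them accordingly.

Call $\theta$ \emph{regular at} $z\in C^\circ$ if there is no non-constant $J_\theta$-holomorphic disc on $\Sigma$, and no such strip between $\Sigma$ and $F_z$. By \eqref{eq:phase}, the boundary class $a$ of such a disc or strip satisfies
\begin{equation}\label{eq:area}
e^{-i\theta}Z(a)=\text{area}>0 .
\end{equation}
So a non-resonant phase is regular at every generic point.

\begin{proposition}\label{prop:floer}
Suppose that $\theta$ is regular at the ends of $\wp$. The signed counts $n(\wp,a)\in\Hom(\sigma_{a(0)},\sigma_{a(1)})$ of solutions of \eqref{eq:cont} are defined and have the following properties.
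\begin{enumerate}
\item[(i)] The sum $\Phi(\wp)=\sum n(\wp,a)[a]$ lies in $\mathcal A$ and depends only on the homotopy class of $\wp$. It is multiplicative under concatenation, and equals $1$ for a constant path.
\item[(ii)] If $n(\wp,a)\neq0$, then for every choice of $\xi$ the class $a$ contains a solution with $G=0$. In particular $\Re Z(a)\geq-c\cdot\mathrm{length}(\wp)$, where $c$ is uniform for paths in a compact set.
\item[(iii)] Fix $\wp$ with ends in $C^\circ$, and fix $a$. There is a finite set of non-regular phases modulo $2\pi$ such that $n_\theta(\wp,a)$ is constant on the regular phases in each complementary interval.
\end{enumerate}
\end{proposition}
\begin{proof}
Trivialize $u^*TX$ as a complex symplectic bundle. The linearized boundary conditions are two paths of complex lines in $\mathbb C^2$, transverse at both ends. Since $\mathbb{CP}^1$ is simply connected, they can be deformed to constant paths, keeping the ends transverse. So every solution has index zero.

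By \eqref{eq:energy} and Lemma~\ref{lem:confine}, solutions with $\Re Z(a)\leq E$ have bounded energy and stay in a compact set. Spheres, and discs on a fibre, are constant by exactness. Discs on $\Sigma$ and breaking at the ends are excluded by regularity. Hence these solutions form a compact space and represent finitely many classes. The same holds for compact families of data with fixed ends.

A small generic change of $G$, supported in a neighbourhood of the solutions in question, makes them regular. Indeed, $X_G$ can be varied freely at a point of any solution. This defines the counts. The choices of $\xi$ for a given path form a convex set, so compact cobordisms give independence of the choices and homotopy invariance. Gluing gives multiplicativity. For a constant path and $\xi=G=0$, the only solutions are the constant strips, which are regular. This proves (i). Letting $G\to0$ gives the first claim of (ii). The second follows from \eqref{eq:energy}, with $|\xi_s|\leq|\wp'(s)|$.

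For (iii), fix $\xi$ and let $\theta$ vary. Solutions in the class $a$ have uniformly bounded energy and lie in one compact set. Compactness can fail only through a disc or a strip of bounded area in that set. By Gromov compactness, these represent finitely many classes as $\theta$ ranges over the circle. Each class determines $\theta$ by \eqref{eq:area}. Between these finitely many phases we obtain compact cobordisms.
\end{proof}

At a regular phase the Floer complex of $F_z$ and $\Sigma$ has zero differential. For a local system $\bar\cL$ on $\Sigma$, it equals $\bigoplus_{x\mapsto z}\sigma_x\otimes\bar\cL_x\otimes\Lambda$. The \emph{family Floer local system} has these fibres, and its parallel transport is \eqref{eq:transport} with $n$ in place of $\bF$. We shall see that $\sigma$ is almost flat. For almost flat $\cL$ we then take $\bar\cL=\cL\otimes\sigma$.

\subsection{Short paths}
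The next lemma replaces adiabatic degeneration. It applies at branch values as well.

\begin{lemma}\label{lem:short}
Let $\theta$ be non-resonant, $z\in\Ct$ and $E>0$. There are a disc $U$ about $z$ and a finite set $\cS$ of charges at $z$, each constant or with $Z>0$, with the following property. For every path $\wp$ in $U$ with generic ends, each term of $\Phi(\wp)$ with $\Re Z\leq E$ lies in the block of an element of $\cS$. If $z\in C^\circ$, we may also arrange that the terms in trivial blocks add up to $D(\wp)$.
\end{lemma}
\begin{proof}
Suppose that paths $\wp_m$ shrink to $z$, with $n(\wp_m,a_m)\neq0$ and $\Re Z(a_m)\leq E$. There are countably many charges at $z$. So it suffices to find a subsequence for which the $a_m$ lie in the block of a single charge $A$, and to show that $A$ is constant or $Z(A)>0$.

By homotopy invariance we may take $\wp_m$ to be straight segments, with $\xi^m\to0$ in $C^\infty$ and fixed support. Let $u_m$ be a solution in the class $a_m$ with $G=0$. The $u_m$ eventually have energy at most $E+1$, and they lie in a compact set. There is no bubbling, so all their derivatives are uniformly bounded.

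Fix a disc $U_0$ about $z$. There is $\eta>0$ such that, for large $m$,
\begin{equation}\label{eq:near}
\int_0^1|\partial_tu_m(s,t)|\,dt<\eta\quad\Longrightarrow\quad\pi(u_m(s,0))\in U_0 .
\end{equation}
The set of $s$ for which $\pi(u_m(s,0))\notin U_0$ therefore has measure at most $(E+1)/\eta^2$. So the part of $u_m(\cdot,0)$ that is not above $U_0$ has bounded length. Collapsing the discs above $U_0$ to their centres shows that the central charges of the $a_m$ have representatives of bounded length. Along a subsequence they all equal one charge $A$.

By \eqref{eq:phase} and \eqref{eq:cont},
\[ \Omega(\partial_su_m,\partial_tu_m)=|\partial_tu_m|^2+\Omega(X_{H^m_s},\partial_tu_m). \]
The integral of the last term tends to zero, and so does the integral of $\lambda$ along $t=1$. Stokes' theorem gives $Z(A)=\lim E(u_m)$, which is real and non-negative. If it is zero, the derivative bounds imply that $\partial_tu_m\to0$ uniformly. By \eqref{eq:near} the whole lower boundary then stays above $U_0$, and $A$ is constant.

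Finally let $z\in C^\circ$. Non-constant strips between $\Sigma$ and fibres near $F_z$ have area bounded below, since the intersections are transverse. Solutions in a trivial block have smaller energy than this when $\wp$ is short. They cannot break while $\wp$ shrinks to a point. Their count is therefore that of the constant strip, transported along $\wp$ by $\sigma$.
\end{proof}

\section{The local structure of soliton counts}\label{sec:local}
Let $\theta$ be non-resonant, and let $\mu$ be a soliton count for a sign system $\sigma$. A small transverse circle about any point $z\in\Ct$ satisfies
\begin{equation}\label{eq:circle}
\bF(\text{circle})=1 .
\end{equation}
Expand the left side by \eqref{eq:detour}. It is a sum of words whose letters are the charges met along the circle. By (S1), any fixed block receives contributions from only finitely many letters, once the circle is small. These lie on rays, or on half-edges at charges with $Z>0$.

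\subsection{Rays}
\begin{lemma}\label{lem:rays}
The sign system $\sigma$ is almost flat. The values of $\mu$ on the rays at a ramification point are determined by $\Sigma$ and $\sigma$, and are bounded in terms of $N$.
\end{lemma}
\begin{proof}
Let $x$ have ramification index $k$. Only rays at $x$ contribute to the trivial block of $x$ in \eqref{eq:circle}. This block is a product of unipotent $k\times k$ matrices and a signed cyclic permutation. Taking determinants shows that the holonomy of $\sigma$ around $x$ is $(-1)^{k-1}$.

Let $k\geq2$ and write $z=t^k$. Smoothness of $\Sigma$ gives $p=p_x+c_1t+\cdots$ with $c_1\neq0$. So the charge from $t_i$ to $t_j$ in the trivial block has
\begin{equation}\label{eq:airy}
Z=cz(t_j-t_i)(1+O(t)),\qquad c\neq0 .
\end{equation}
For each direction at $z=0$, let $w_i$ be the unit complex number in the direction of $czt_i$. There is a ray $i\to j$ in each direction where $w_j-w_i>0$. Directions together with ordered pairs $i\neq j$ form $k-1$ circles. On each circle, $w_j-w_i$ winds $k+1$ times at constant speed. So it is positive at $k^2-1$ points and negative at $k^2-1$ points. A line meets the unit circle at most twice, so rays with the same direction have disjoint labels. Their wall factors combine to $S=1+\sum m_{ij}E_{ij}$, where the $E_{ij}$ are matrix units and the $m_{ij}$ are the values of $\mu$.

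Let $m'_{ij}$ be a second solution of \eqref{eq:circle} in this block. Transport a $k\times k$ matrix $Y$ around the circle by replacing it with $S^{-1}YS'$ at each ray direction. The result is single-valued, since both monodromies are trivial. At such a direction, $Y_{ij}$ changes by multiples of entries $Y_{i'j'}$ for which
\begin{equation}\label{eq:correction}
w_{j'}-w_{i'}=w_j-w_i-r,\qquad r>0 .
\end{equation}
Where $w_j-w_i<0$, no ray starts at $i$ or ends at $j$, so $Y_{ij}$ does not change. Require $Y_{ij}=0$ at these $k^2-1$ points. There are $k^2$ unknowns, so there is a solution $Y\neq0$.

We claim that $Y$ is diagonal between ray directions. Let $\alpha\in[0,\pi]$ be the angle between $w_j-w_i$ and the negative real axis. It is monotone on each interval between ray directions. Suppose that some off-diagonal entry is non-zero on an interval. Choose the entry and interval for which $\alpha_0=\inf\alpha$ is smallest. The imposed conditions give $\alpha_0>0$, and clearly $\alpha_0<\pi$. Consider the endpoint where $\alpha=\alpha_0$. The entry vanishes on the other side of it, by minimality. The entries in \eqref{eq:correction} are off-diagonal there and have smaller angle, so they vanish on both sides. Hence the chosen entry does not change at this endpoint, a contradiction.

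By \eqref{eq:correction}, diagonal entries change only by multiples of off-diagonal ones, so they are constant. The sheets are permuted transitively, so $Y$ is a non-zero scalar. Thus $S=S'$ in every direction. Up to relabelling and signs, the equation just solved depends only on $k$. This gives the bound.
\end{proof}

For $k=2$ the three values are $\pm1$, since
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)
\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)
\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)=
\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\subsection{Joints}
For a charge $a$ with $Z(a)>0$, let $|\mu|(a)$ be the maximum of $|\mu|$ on the half-edges at $a$. Define $|\mu|^{\rm in}(a)$ and $|\mu|^{\rm out}(a)$ in the same way from the incoming and outgoing half-edges. A \emph{factorization} of $a$ is an expression $a=b_1\cdots b_m$ with $m\geq2$, in which the $b_i$ are charges at the same point with $Z(b_i)>0$.

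\begin{lemma}\label{lem:joint}
Let $a$ be a charge at $z$ with $Z(a)>0$. The following hold with constants depending only on $N$.
\begin{enumerate}
\item[(i)] The outgoing values of $\mu$ at $a$ are determined by the incoming values at $a$ and by the values on the half-edges at charges $b$ at $z$ with $0<Z(b)<Z(a)$. Moreover,
\[
|\mu|^{\rm out}(a)\lesssim|\mu|^{\rm in}(a)+\sum_{a=b_1\cdots b_m}\ \prod_i|\mu|(b_i).
\]
\item[(ii)] If $z\in C^\circ$, then the values on the two half-edges at $a$ satisfy
\[
|\mu^{\rm out}(a)-\mu^{\rm in}(a)|\lesssim{\sum}'\prod_i|\mu|(b_i).
\]
This sum is restricted to factorizations in which the arcs through the $b_i$ do not all have the same image near $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $a$ run from $x$ to $y$. Base the circle just before a narrow sector around the outgoing direction $v$. Choose the sector to contain no rays other than those tangent to $v$. The block of $a$ in \eqref{eq:circle} is a matrix equation, indexed by a sheet $i$ through $x$ and a sheet $j$ through $y$. Each word in it contains either one letter on a half-edge at $a$, or a sequence of letters that gives a factorization of $a$. All its other letters lie on rays. By Lemmas~\ref{lem:acyclic} and~\ref{lem:rays}, the rays contribute bounded, known factors, and each factorization gives boundedly many words.

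It remains to invert the linear map that acts on the outgoing values. The part of the circle after the sector contributes a common right factor with bounded inverse, which we remove. Inside the sector, the outgoing half-edge labelled $(i,j)$ contributes $E_{ij}$, together with products of $E_{ij}$ and rays tangent to $v$. Use the numbers $w_i$ of Lemma~\ref{lem:rays} in the direction $v$, with $w_i=0$ at an unramified point. Multiplying by such a ray on either side strictly increases $\Re(w_j-w_i)$. So the linear map is unitriangular with bounded entries, and its inverse is bounded.

(ii) Let $e^{Y_+}$ and $e^{Y_-}$ be the wall factors of the image of the arc through $a$, on the outgoing and incoming sides of $z$. Take both from right to left. Equation \eqref{eq:circle} reads $e^{Y_+}=Pe^{Y_-}Q$, where $P$ and $Q$ are products of wall factors of other curves through $z$. Hence $Y_+-Y_-=\log(Pe^{Y_-}Q)-Y_-$ is a sum of words, each with a letter from another curve. Such a letter is not $a$ itself. If all the letters of a word lie over one curve, then so does their product. So the words equal to $a$ give factorizations of the stated kind.
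\end{proof}

\subsection{Uniqueness}\label{sec:unique}
By completeness there is a smooth proper function $h:\Ct\to[0,\infty)$ that vanishes near the branch values and satisfies $|dh|\leq\frac12|\lambda_i-\lambda_j|$ for all $i\neq j$. In the ends one can take a small multiple of $-\log|z|$, up to a constant. Define the \emph{height} of a charge $a$ at $z$ with $Z(a)\geq0$ to be $Z(a)+h(z)$. It increases strictly along $\Gamma$, and the factors in a factorization of $a$ have smaller height than $a$. By (S1), the height is a proper function on the closure of the support of $\mu$.

\begin{proposition}\label{prop:unique}
For each sign system there is at most one soliton count.
\end{proposition}
\begin{proof}
Suppose that $\mu\neq\mu'$. Let $a$ have minimal height in the closure of the set where they differ. By Lemma~\ref{lem:rays}, $a$ is not constant, so $Z(a)>0$. By minimality, $\mu$ and $\mu'$ agree on the incoming half-edges at $a$. They also agree near every charge at the same point with smaller positive $Z$. By Lemma~\ref{lem:joint}(i) they agree on the outgoing half-edges, a contradiction.
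\end{proof}

The same induction on height computes $\mu$. Walls start as the rays, and $\mu$ is constant along a trajectory except where that trajectory factors through walls of lower height. At an ordinary crossing of composable walls $b_1,b_2$, the proof of Lemma~\ref{lem:joint}(ii) changes $\mu(b_1b_2)$ by $\pm\mu(b_1)\mu(b_2)$. These are the rules of \cite{GMN}.

\section{Convergence}\label{sec:conv}
We bound a soliton count $\mu$ at a non-resonant phase. All constants in this section depend only on $\Sigma$ and $\kappa$, unless a path is mentioned. In particular they do not depend on $\theta$. Blocks will be regarded as sets of charges.

\subsection{Charts}
\begin{lemma}\label{lem:branchdisc}
Each branch value has a disc $U$ about it, independent of $\theta$, over which the trivial blocks meet $\Gamma$ only in the rays, and $\mu$ is constant on each ray.
\end{lemma}
\begin{proof}
By \eqref{eq:airy}, there is a disc $\hat U$ over which, for every $\theta$, the trivial blocks meet $\Gamma$ only in the rays, and each ray stays in a narrow sector around its direction. Rays with the same direction have disjoint labels. So no two charges on rays over $\hat U$ are composable.

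Let $\delta_0>0$ bound $\int\min_{i\neq j}|\lambda_i-\lambda_j|$ from below, for paths from the half-size disc $\frac12\hat U$ to $\partial\hat U$. Take a point of the support of $\mu$ over $\frac12\hat U$ in a non-trivial block, and follow $\Gamma$ backwards. Where the support stops, Lemma~\ref{lem:joint} lets us pass to a factor that lies in the support and in a non-trivial block. By (S1), this process meets finitely many vertices and cannot reach $Z=0$. So it reaches $\partial\hat U$, and the original point has $Z\geq\delta_0$.

Choose $U\subset\frac12\hat U$ so that $|Z|<\delta_0$ on the trivial blocks. By Lemma~\ref{lem:joint}(ii), a jump of $\mu$ on a ray over $U$ needs a factorization whose factors lie in the support. These factors have $Z<\delta_0$, so they lie on rays. This is impossible.
\end{proof}

Choose a locally finite family of discs $U_\alpha$, with smaller concentric discs $U'_\alpha$ that cover $\Ct$. Include one disc from Lemma~\ref{lem:branchdisc} for each branch value, and let no other $U_\alpha$ contain a branch value. Near the punctures, use translates of two fixed small discs in $w=\log z$, centred on a lattice. There are constants $M,\delta>0$ with the following properties.
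\begin{itemize}
\item[(C1)] Each block over one of the $U_\alpha$ meets at most $M$ other such blocks, and $\ell$ varies on it by at most $M$.
\item[(C2)] Each path from $U'_\alpha$ to $\partial U_\alpha$ has $\int\min_{i\neq j}|\lambda_i-\lambda_j|\geq\delta$. Also $Z\geq\delta$ on the part of a ray that lies over a second disc.
\item[(C3)] For any two blocks over $U_\alpha$, possibly equal, the images of their arcs of $\Gamma$ meet without coinciding at no more than $M$ interior points. A segment in $U_\alpha$ crosses the arcs of one block transversally at most $M$ times.
\end{itemize}
Properties (C1) and (C2) follow from compactness, completeness and \eqref{eq:airy}.

For (C3) we use uniform finiteness in the o-minimal structure $\mathbb R_{\rm an}$ \cite{DM}. Consider a family of sets defined by finitely many polynomial equations and inequalities in real parameters and in functions analytic near a compact box. Then the number of connected components of these sets, and hence of their isolated points, is uniformly bounded. Over a fixed disc, substitute $z=t^q$ to make the sheets single-valued. The arcs of every block, at every phase, then lie in level sets $\Im(\beta f_{ij})=c$. Here $|\beta|=1$, $c\in\mathbb R$, and the $f_{ij}$ are finitely many fixed holomorphic functions. The points in (C3) are isolated points of an intersection of two such sets, or of one such set and a segment.

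The discs in an end form one more such family. There $\lambda_j-\lambda_i=t^{-m}g(t)\,dw$ with $g$ holomorphic at $t=0$. On the disc $w=w_0+\zeta$, a primitive has the form $\tau^{-m}f_{ij}(\zeta,\tau)$, where $\tau=e^{w_0/q}$ and $f_{ij}$ is holomorphic in both variables up to $\tau=0$. The level sets are again $\Im(\beta f_{ij})=c$, with $\tau$ as an extra parameter. This proves (C3).

\subsection{The exponential bound}
\begin{proposition}\label{prop:bound}
For every $\kappa\geq0$ there is $R_0$ such that
\[
\sum_\alpha\ \sum_{A}\ \sup_{a\in A,\ Z(a)>0}|\mu|(a)\,e^{\kappa\ell(a)-R_0Z(a)}\leq1,
\]
where $A$ runs over the non-trivial blocks over $U_\alpha$.
\end{proposition}
\begin{proof}
Fix $E>0$ and $R\geq0$. For a charge with $Z(a)>0$ and height at most $E$, put $w(a)=|\mu|(a)e^{\kappa\ell(a)-RZ(a)}$. Put $w(a)=0$ for all other charges. Let $w(A)$ be the supremum of $w$ on $A$, and let $w'(A)$ be its supremum on the part over $U'_\alpha$. Set
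\[ W(R)=\sum_\alpha\sum_Aw(A),\qquad W'(R)=\sum_\alpha\sum_Aw'(A), \]
with sums over non-trivial blocks. By (S1) these sums are finite, and $Z$ has a positive lower bound on the charges that contribute. So $W$ is continuous and tends to zero as $R\to\infty$. The constants below are independent of $E$ and $R$. On rays, $|\mu|$ and $w$ are bounded by Lemmas~\ref{lem:rays} and~\ref{lem:branchdisc}.

\paragraph{Step 1.}
Every charge in a non-trivial block over $U_\alpha$ lies over some $U'_\beta$. Its block over $U_\beta$ is either non-trivial, or the charge lies on a ray and $\beta\neq\alpha$. The second case affects boundedly many blocks, and it gives $w\lesssim e^{-R\delta}$ by (C2). Hence (C1) gives
\begin{equation}\label{eq:step1}
W\lesssim W'+e^{-R\delta}.
\end{equation}

\paragraph{Step 2.}
Fix a non-trivial block $A$ over $U_\alpha$. Put
\[ Q(A)=\sum_{A=B_1\cdots B_m}w(B_1)\cdots w(B_m), \]
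where $2\leq m\leq N-1$ and the $B_i$ are non-trivial blocks over $U_\alpha$. We apply Lemma~\ref{lem:joint} at the charges in $A$, using (i) over the centre and (ii) elsewhere in the interior. Call a term \emph{nonlinear} if at least two of its factors lie in non-trivial blocks. By (C3), a fixed sequence $B_1,\dots,B_m$ gives nonlinear terms over boundedly many points. Recall that $Z$ is additive and $\ell$ is subadditive. It follows that the sum of all nonlinear terms at charges $a\in A$ of height at most $E$, each weighted by $e^{\kappa\ell(a)-RZ(a)}$, is $\lesssim Q(A)$.

In every other factorization term, one factor lies in $A$ and the rest lie on rays. Such a term can occur only over a point where an arc of $A$ meets a ray without coinciding with it. Let $V$ be the set of charges in $A$ with $Z>0$ that lie over these points or over the centre. By (C3), $V$ has bounded size.

Start at a charge $a\in A$ over $U'_\alpha$, of height at most $E$, and follow $\Gamma$ backwards. Away from $V$, the value of $\mu$ changes only by nonlinear terms. At a point of $V$, an outgoing value is bounded by a constant times the sum of three kinds of contributions:
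\begin{itemize}
\item the incoming values at that point;
\item values at points of $V$ over the same base point with smaller $Z$;
\item nonlinear terms.
\end{itemize}
Continue backwards from each value of the first two kinds. Since $Z$ decreases, no branch of this process returns to a point of $V$ that it has left. So its depth and its branching are bounded. A branch ends either near $Z=0$, where $\mu$ vanishes because $A$ is non-trivial, or over $\partial U_\alpha$. In the second case it projects to a path from $U'_\alpha$ to $\partial U_\alpha$, so $Z$ has dropped by at least $\delta$. All charges met have height at most $E$. Multiplying by $e^{\kappa\ell(a)-RZ(a)}$ and using (C1), we obtain
\begin{equation}\label{eq:step2}
w'(A)\lesssim e^{-R\delta}w(A)+Q(A).
\end{equation}

\paragraph{Step 3.}
Summing \eqref{eq:step2} and using \eqref{eq:step1} gives a constant $c$ with
\[
W\leq c\,e^{-R\delta}(1+W)+c\sum_{m=2}^{N-1}W^m .
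\]
Choose $0<\eta<1$ with $c\sum_{m=2}^{N-1}\eta^m<\eta/2$, and then $R_0$ with $2ce^{-R_0\delta}<\eta/2$. The inequality shows that $W(R)\neq\eta$ for $R\geq R_0$. Since $W$ is continuous and tends to zero, $W(R_0)<\eta$. The number $R_0$ does not depend on $E$, so we may let $E\to\infty$.
\end{proof}

\begin{corollary}\label{cor:pathbound}
Let $\wp$ have ends in $C^\circ$. For all non-resonant phases at which its ends are generic,
\[
\sum_a|\bF(\wp,a)|\,e^{\kappa\ell(a)-R_0\Re Z(a)}\leq c(\wp,\kappa).
\]
Every class with $\bF(\wp,a)\neq0$ satisfies $\Re Z(a)\geq-c(\wp)$ and $|\Im Z(a)|\leq c(\wp)$.
\end{corollary}
\begin{proof}
Represent $\wp$ by a broken line in $C^\circ$ with at least two segments, each in the interior of some $U_\alpha$. For a given phase, move the corners slightly to make it transverse. The weighted sum in the statement is a submultiplicative norm, so it suffices to treat one segment.

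A term of \eqref{eq:detour} consists of charges with $Z>0$ and of lifts of disjoint pieces of the segment. The lifted pieces make a bounded total contribution to $\ell$ and to $Z$. This proves the last assertion. By (C3), each block is crossed at most $M$ times. The norm is therefore at most a constant times $\exp(M\sum_A\sup_A|\mu|e^{\kappa\ell-R_0Z})$, where $A$ runs over all blocks over $U_\alpha$. This is bounded by Proposition~\ref{prop:bound} and the bound on rays.
\end{proof}

\section{Wall-crossing analysis}\label{sec:wall}
\subsection{The Floer soliton count}
\begin{proposition}\label{prop:exist}
Let $\theta$ be non-resonant, and let $\sigma$ be the system of orientation lines. There is a soliton count $\mu$ for $\sigma$ such that $\bF(\wp)=\Phi(\wp)$ for every transverse path $\wp$.
\end{proposition}
\begin{proof}
Fix $z\in\Ct$ and $E>0$. Take $U$ and $\cS$ from Lemma~\ref{lem:short} for the bound $E+1$. Close $\cS$ under composition; it remains finite by Lemma~\ref{lem:acyclic}. Shrink $U$ so that $Z$ varies by less than $1$ on each block. Shrink it further so that the half-edges at elements of $\cS$ project to arcs from $z$ to $\partial U$, any two of which coincide or meet only at $z$. For paths in $U$, every term of $\Phi$ lies in a block whose central charge has $\Re Z\geq0$. We may therefore compute modulo the blocks whose central charge has $\Re Z>E$.

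Now apply Lemma~\ref{lem:short} at a point $z_1\in U\setminus\{z\}$. For paths $\wp$ close to $z_1$, the terms of $\Phi(\wp)-D(\wp)$ come from charges in $\Gamma$ over $z_1$. Those that survive the truncation lie in blocks of $\cS$, and hence on the half-edges above. So $\Phi=D$ near every point off our finitely many arcs. By subdivision, $\Phi=D$ on paths inside one complementary sector.

For a path that crosses one arc at $z_1$, we similarly get $\Phi=DSD$, where $S-1$ is a combination of charges on half-edges over that arc. Homotopy invariance shows that $S$ is constant along the arc. By Lemma~\ref{lem:acyclic}, $\log S$ is a polynomial in $S-1$. It is again a combination of charges on these half-edges. Define $\mu$ on them by $\log S=\sum\pm\mu(a)[a]$, with the signs of Section~\ref{sec:nonab}. Put $\mu=0$ on the rest of $\Gamma$ in the blocks we have kept.

Away from crossing points, this value of $\mu(a)$ can be read off from $\Phi$ on any sufficiently short path across the arc through $a$. So it does not depend on $z$, $U$ or $E$. This defines $\mu$, and (S1) holds by construction.

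Finally, let $\wp$ be transverse. For any $E$, we can cut it into pieces on which $\Phi$ and $\bF$ agree up to terms with $\Re Z>E$. On all subpaths of $\wp$, the terms of $\Phi$ and $\bF$ have $\Re Z\geq-c(\wp)$, by Proposition~\ref{prop:floer}(ii) and \eqref{eq:detour}. A telescoping sum shows that $\Phi(\wp)-\bF(\wp)$ has only terms with $\Re Z>E-2c(\wp)$. Hence $\Phi(\wp)=\bF(\wp)$, and (S2) follows from Proposition~\ref{prop:floer}(i).
\end{proof}

\subsection{Proof of non-abelianization}
\begin{proof}[Proof of Theorem~\ref{thm:network} and Theorem~\ref{thm:main}(i)]
Proposition~\ref{prop:exist} gives a soliton count for the system of orientation lines, which is therefore almost flat by Lemma~\ref{lem:rays}. Twisting as in Section~\ref{sec:nonab} gives one for every almost flat sign system. It is unique by Proposition~\ref{prop:unique}. So the rule $\bF$ of Proposition~\ref{prop:exist} is the path-lifting rule of the spectral network, and $n(\wp,a)=\bF(\wp,a)$. With $\bar\cL=\cL\otimes\sigma$, both local systems have the parallel transport \eqref{eq:transport}.
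\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and Theorem~\ref{thm:conv}]
We restore $\theta$ to the notation. Fix $\wp$ with ends in $C^\circ$. All but countably many phases $\theta'$ are non-resonant and make both ends generic. Limits are taken through these phases. By Proposition~\ref{prop:floer}(iii), each $n_{\theta'}(\wp,a)=\bF_{\theta'}(\wp,a)$ is eventually constant as $\theta'$ tends to $\theta$ from either side. If $\theta$ is regular at both ends, the two limits equal $n_\theta(\wp,a)$. Corollary~\ref{cor:pathbound} and Fatou's lemma give \eqref{eq:bound}.

The coefficients are integers. So Corollary~\ref{cor:pathbound} with $\kappa=1$ shows that every class occurring in $\Phi_{\theta'}(\wp)$ satisfies
\[ \ell(a)\leq R_0\Re(e^{-i\theta'}Z(a))+c(\wp). \]
Only finitely many classes with given ends have bounded length. Hence the limiting sums lie in $\mathcal A$. Moreover, $\Re(e^{-i\theta'}Z)$ is uniformly bounded below on the classes that occur. So the coefficient of a fixed class in $\Phi_{\theta'}(\wp_1)\Phi_{\theta'}(\wp_2)$ involves a finite set of classes that is independent of $\theta'$. Multiplicativity therefore passes to the limit, as does homotopy invariance. Thus the limits define local systems.

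Since $\Sigma$ has cylindrical ends, $|\bar\cL(a)|\leq c\,e^{\kappa\ell(a)}$ for classes with fixed endpoints, where $c$ and $\kappa$ are locally uniform in $\cL$. By Corollary~\ref{cor:pathbound}, on the classes occurring for $\wp$, the imaginary part of $e^{-i\theta}Z(a)$ is bounded and the real part is bounded below. So \eqref{eq:bound} gives absolute and locally uniform convergence of
\[ \sum_a n_{\theta\pm}(\wp,a)\otimes\bar\cL(a)\,e^{-Z(a)/\hbar} \]
whenever $\Re(e^{i\theta}/\hbar)\geq R$. Absolutely convergent series can be multiplied term by term. These sums therefore form a representation of the path groupoid.
\end{proof}

\begin{corollary}\label{cor:exact}
Suppose that $\Re\lambda$ is exact on $\Sigma$. Then for every $\epsilon>0$ the family Floer local system of $\epsilon\Sigma$ is defined over $\mathbb C$, and it is the non-abelianization of $\cL$ along the spectral network of $\Sigma$ at phase zero.
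\end{corollary}
\begin{proof}
All periods are imaginary, so phase zero is non-resonant. The number $\Re Z(a)$ depends only on the ends of $a$. Hence every $\Phi(\wp)$ is a finite sum, and we may put $T=1$. Rescaling does not change $\Gamma$ or the conditions (S1) and (S2). By uniqueness, $\epsilon\Sigma$ has the same soliton count as $\Sigma$. Now apply Theorem~\ref{thm:main}(i).
\end{proof}

This applies to the almost complex structure of \cite{Nho}. That structure is the conical Sasaki structure of a conformal metric, so its metric is $I$-invariant and (J1) holds. In the flat coordinates at infinity, $\epsilon\Sigma$ consists of parallel complex lines, so monotonicity gives (J2). For $N=2$ there are no factorizations, and $\mu=\pm1$ on the trajectories leaving the zeroes and vanishes elsewhere. We obtain \cite[Theorem 1.1]{Nho} with no restriction on $\epsilon$.

\end{document}
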